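\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Approximate homomorphisms into finite algebras]
{Ulam stability and near inclusions for finite von Neumann algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every $\eps$-*-homomorphism from an arbitrary C*-algebra into a finite von Neumann algebra is within $C\eps$ of a *-homomorphism, uniformly on the unit ball and in the operator norm, where $C$ is an absolute constant. The map need not be linear, and no amenability or separability is assumed of either algebra. We deduce that a von Neumann algebra which is nearly contained in a finite von Neumann algebra is conjugated into it by a unitary close to the identity. Both statements are known to fail without finiteness. We also show that every pair consisting of a C*-algebra and a finite von Neumann algebra has Johnson's AMNM property.
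\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s_intro}

The question whether a map that almost respects an algebraic structure must be close to one that respects it exactly goes back to Ulam \cite{Ulam}. In operator algebra theory, problems of this kind arose in the early 1970s in the work of Kadison and Kastler \cite{KK}. They were pursued by Christensen for near inclusions \cite{Ch77, Ch80} and by Johnson for almost multiplicative linear maps \cite{Johnson}. Maps that are only approximately linear entered the subject with Farah's work on the Calkin algebra \cite{Farah}, and their stability has since become a basic tool in the rigidity theory of corona algebras \cite{AFT, MV}.

The classical way to correct such a map is to average it, and this requires amenability. McKenney and Vignati \cite{MV} showed that approximate *-homomorphisms from AF algebras into von Neumann algebras are uniformly close to *-homomorphisms. Alekseev, Farah and Thom \cite{AFT} extended this to large classes of nuclear C*-algebras and asked about arbitrary ones. Roydor \cite{Roydor} proved stability for all nuclear domains. He also showed that every non-nuclear C*-algebra admits almost multiplicative complete contractions into a semifinite factor that stay away from all *-homomorphisms. In the separable case, the factor can be taken to be $L(\bb Z\wr \bb F_\infty)\bar\otimes\cl B(\ell^2)$.

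The situation for near inclusions is similar. Christensen showed that a near inclusion $M\subseteq_\gamma N$ of von Neumann algebras is implemented by a unitary close to the identity if $M$ is injective \cite{Ch80}, or if $M$ and $N$ lie in a common finite von Neumann algebra \cite{Ch77}. The two-sided Kadison--Kastler conjecture has recently been proved in general \cite{O_KK}, as has its infinitesimal counterpart, the vanishing of the Hochschild cohomology groups $H^n(N,N)$ \cite{O_KR}. The unrestricted one-sided statement, however, is false \cite{O_near}. In both problems, these results leave open the case of a finite target, such as a free group factor.

Here we settle that case. We show that there is an absolute constant $C$ such that every $\eps$-*-homomorphism from any C*-algebra into any finite von Neumann algebra is within $C\eps$ of a *-homomorphism (Theorem \ref{th_main}). In the language of \cite{AFT}, the class of all C*-algebras is Ulam stable with respect to the class of finite von Neumann algebras. Thus the instability found in \cite{Roydor} requires an infinite target. Both the hypothesis and the conclusion concern the operator norm. The trace norm, for which stability of the hyperfinite II$_1$ factor was proved in \cite{AT}, occurs only at an intermediate stage.

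Section \ref{s_prel} fixes our conventions and states the results we quote, including two from \cite{Roydor}. In Section \ref{s_lin} we show that an approximate *-homomorphism is close, in the trace norm, to a linear map. For this we pack several unitaries into the rows of a single element, a device familiar from work on the similarity problem (see, for example, \cite{Pisier}).

Section \ref{s_L2} contains the main step. We spread the linear map over a large matrix whose rows and columns are indexed by unitaries. A minimax argument selects these unitaries so that, in the limit, the matrix has the same left and right moduli at every unitary of the domain. Its polar part is then an exact Jordan homomorphism. The argument is a finitary relative of the double ergodicity of Poisson boundaries \cite{BM, Kai}. The general idea of replacing an invariant mean by random products of unitaries is not new: it underlies \cite{DP} and is, as far as we know, also used in \cite{O_KR}.

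In Section \ref{s_norm} we return to the operator norm. A quantitative form of the Ryll-Nardzewski argument \cite{NA} gives a mean that is almost invariant on the functions we need. Combined with Christensen's method \cite{Ch77}, it allows us to correct the map on larger and larger corners without accumulating errors. Section \ref{s_app} treats near inclusions and almost multiplicative linear maps. The results of \cite{O_KK, O_KR} are not used, and the solution of the similarity problem \cite{O_sim} is needed only in Theorem \ref{th_near} (ii).

\section{Preliminaries}\label{s_prel}

This section sets up notation and records the known results on which the proofs rely. The closed unit ball of a C*-algebra $A$ is denoted by $A_1$ and, if $A$ is unital, its unitary group by $\cl U(A)$. We do not require *-homomorphisms to be unital.

\subsection{Approximate *-homomorphisms}

\begin{definition}\label{d_eps}
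Let $A$ be a C*-algebra, $N$ a von Neumann algebra and $\eps>0$. A map $\phi:A_1\to N_1$ is an \emph{$\eps$-*-homomorphism} if the elements
\[
\phi(a+b)-\phi(a)-\phi(b),\quad \phi(\lambda a)-\lambda\phi(a),\quad
\phi(ab)-\phi(a)\phi(b),\quad \phi(a^*)-\phi(a)^*
\]
have norm at most $\eps$ whenever $a,b\in A_1$, $|\lambda|\le1$ and, for the first one, $a+b\in A_1$. It is \emph{normalised} if $A$ is unital, $\phi(1)=1$ and $\phi(\cl U(A))\subseteq\cl U(N)$.
\end{definition}

We write $x=O(\eps)$ if $\norm{x}\le C\eps$ for an absolute constant $C$, and $x\approx y$ if $x-y=O(\eps)$. We write $x=o(1)$ if $\norm{x}\le\omega(\eps)$ for an absolute function $\omega>0$ with $\lim_{\eps\to0}\omega(\eps)=0$. In particular, $C$ and $\omega$ do not depend on any algebra, map or matrix size. For maps, these symbols are understood uniformly on the unit ball. Except in the statements of Theorems \ref{th_main} and \ref{th_amnm}, we assume that $\eps$ is below a suitable absolute threshold.

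In \cite{AFT, MV, Roydor}, the map is defined on all of $A$ and the restriction $a+b\in A_1$ is absent. This changes $\eps$ only by a constant factor, as one sees by letting $\phi(a)=\norm{a}\phi(a/\norm{a})$ for $\norm{a}>1$.

Approximate additivity and homogeneity give
\begin{equation}\label{eq_lip}
\norm{\phi(a)}\le\norm{a}+\eps,\qquad \norm{\phi(a)-\phi(b)}\le\norm{a-b}+O(\eps).
\end{equation}
If $A$ is unital, every $a\in A_1$ can be written as $\sum_{j=1}^4\lambda_ju_j$ with $u_j\in\cl U(A)$ and $|\lambda_j|=\frac12$, and then
\begin{equation}\label{eq_four}
\phi(a)\approx\sum_{j=1}^4\lambda_j\phi(u_j).
\end{equation}

\begin{remark}\label{r_normalise}
(i) Suppose that $\phi:A_1\to N$ is bounded by an absolute constant and that the four elements in Definition \ref{d_eps} are $O(\eps)$. Since $\phi(a)^*\phi(a)\approx\phi(a^*a)$, the number $s=\sup_a\norm{\phi(a)}$ satisfies $s^2\le s+O(\eps)$. Hence $\phi/\max\{1,s\}$ is an $O(\eps)$-*-homomorphism within $O(\eps)$ of $\phi$.

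(ii) Suppose, in addition, that $A$ is unital and $\phi(1)\approx1$. Then $\phi(u)^*\phi(u)\approx1\approx\phi(u)\phi(u)^*$ for $u\in\cl U(A)$. After the rescaling in (i), replace $\phi(1)$ by $1$ and every other $\phi(u)$ by its polar part. The result is a normalised $O(\eps)$-*-homomorphism within $O(\eps)$ of $\phi$.
\end{remark}

The following facts are \cite[Lemma 2.2]{Roydor} and the positive half of \cite[Theorem A]{Roydor}, with the uniform modulus obtained in \cite[Section 2.2]{Roydor}.

\begin{theorem}[Roydor]\label{th_roydor}
Let $\phi:A_1\to N_1$ be an $\eps$-*-homomorphism.
\begin{enumerate}[\rm(i)]
\item For every convex combination of elements of $A_1$, of any length, we have $\phi(\sum_i\lambda_ia_i)\approx\sum_i\lambda_i\phi(a_i)$.
\item If $A$ is nuclear, there is a *-homomorphism $\sigma:A\to N$ with $\sigma-\phi=o(1)$.
\end{enumerate}
\end{theorem}

\subsection{Jordan homomorphisms}

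A \emph{Jordan *-homomorphism} is a linear map that preserves adjoints and squares. Part (i) below is due to Russo and Dye \cite{RD}, and part (ii) to St{\o}rmer \cite[Theorem 3.3]{Stormer}.

\begin{theorem}\label{th_jordan}
Let $A$ be a unital C*-algebra and $\theta:A\to\cl B(\cl H)$ a unital linear map.
\begin{enumerate}[\rm(i)]
\item If $\theta$ maps unitaries to unitaries, then it is a Jordan *-homomorphism.
\item If $\theta$ is a Jordan *-homomorphism, there is a central projection $p\in\theta(A)''$ such that $p\theta$ is multiplicative and $(1-p)\theta$ is anti-multiplicative.
\end{enumerate}
\end{theorem}

\subsection{Correspondences}\label{ss_corr}

We refer to \cite{AP} for this material. A \emph{tracial von Neumann algebra} $(N,\tau)$ is a von Neumann algebra with a faithful normal tracial state. Every finite von Neumann algebra is a direct sum of such algebras. We let $N$ act on $L^2(N)$ by left multiplication, and write $\hat n$ for $n\in N$ when we wish to stress that it is viewed as a vector.

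A \emph{right $N$-module} is a Hilbert space $\cl H$ with a normal unital right action of $N$. Let $Q(\cl H)$ be the commutant of this action and $E(\cl H)$ the space of bounded module maps $L^2(N)\to\cl H$. If $x\in E(\cl H)$ and $n\in N$, then $xn\in E(\cl H)$, $x^*x\in N$ and $xx^*\in Q(\cl H)$. We set $\norm{x}_2=\norm{x\hat1}=\tau(x^*x)^{1/2}$. The algebra $Q(\cl H)$ has a faithful normal semifinite trace $\Tr$ with $\Tr(xx^*)=\tau(x^*x)$. A vector $\xi$ with $\norm{\xi n}\le\norm{n}_2$ for all $n\in N$ determines a contraction $x\in E(\cl H)$ by $x\hat n=\xi n$.

For a unital C*-algebra $A$, an \emph{$A$-$N$-correspondence} is a pair $(\pi,\cl H)$, where $\cl H$ is a right $N$-module and $\pi:A\to Q(\cl H)$ is a unital *-homomorphism. If $\Phi:A\to N$ is unital and completely positive, Stinespring's construction on $A\odot L^2(N)$ gives a correspondence and an isometry $x\in E(\cl H)$ with $\Phi=x^*\pi(\cdot)x$.

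\section{Linear approximation in the trace norm}\label{s_lin}

In this section we approximate an $\eps$-*-homomorphism by a linear map into $L^2(N)$. We first pass to the bidual, so that the finite type I part can be separated from the part that contains arbitrarily large matrix algebras.

\subsection{Extension to the bidual}

\begin{lemma}\label{l_bidual}
Every $\eps$-*-homomorphism $\phi:A_1\to N_1$ extends to an $O(\eps)$-*-homomorphism $\tilde\phi:(A^{**})_1\to N_1$ with the following property:
\begin{itemize}
\item[$(\dagger)$] if $x_i\to x$ weak* in $(A^{**})_1$ and $y$ is a weak* cluster point of $(\tilde\phi(x_i))_i$, then $y\approx\tilde\phi(x)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\cl G\subseteq(A^{**})_1\times N_1$ be the weak* closed convex hull of the graph of $\phi$. By compactness and Goldstine's theorem, it projects onto $(A^{**})_1$.

We claim that $y\approx y'$ whenever $(x,y),(x,y')\in\cl G$. By Theorem \ref{th_roydor} (i), there are nets $b_i\in A_1$ and $v_i\in N_1$ such that $v_i\approx\phi(b_i)$, $b_i\to0$ weakly and $v_i\to\frac12(y-y')$ weak*. Fix $\kappa>0$ and a normal functional $f$ of norm one, and pass to a tail on which $|f(v_i)-\frac12f(y-y')|<\kappa$. By Mazur's theorem, some convex combination $b$ of the $b_i$ in this tail has norm less than $\kappa$. The corresponding combination $v$ of the $v_i$ satisfies $v\approx\phi(b)$, again by Theorem \ref{th_roydor} (i). Thus $\frac12|f(y-y')|\le2\kappa+O(\eps)$, and the claim follows.

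Choose $\tilde\phi(x)$ with $(x,\tilde\phi(x))\in\cl G$, taking $\tilde\phi(x)=\phi(x)$ for $x\in A_1$. Since $\cl G$ is closed, the claim implies $(\dagger)$. Approximate homogeneity and approximate preservation of adjoints pass to $\tilde\phi$ by $(\dagger)$. Convexity of $\cl G$ gives $\tilde\phi(\frac12(x+x'))\approx\frac12(\tilde\phi(x)+\tilde\phi(x'))$, and hence approximate additivity. Finally, multiplication is separately weak* continuous. One application of $(\dagger)$ therefore gives $\tilde\phi(ax)\approx\tilde\phi(a)\tilde\phi(x)$ for $a\in A_1$ and $x\in(A^{**})_1$, and a second gives it for all $a\in(A^{**})_1$.
\end{proof}

\subsection{Algebras with large matrix subalgebras}

For the rest of the section, $(N,\tau)$ is a tracial von Neumann algebra. The point of the next lemma is that the estimate does not depend on $k$.

\begin{lemma}\label{l_rows}
Let $B$ be a unital C*-algebra that contains a unital copy of $M_n$ for every $n$, and let $\phi:B_1\to N_1$ be an $\eps$-*-homomorphism. For all $u_1,\dots,u_k\in\cl U(B)$, not necessarily distinct, there is a linear map $t:{\rm span}\{u_1,\dots,u_k\}\to N$ such that
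\[
\frac1k\sum_{j=1}^k\norm{t(u_j)-\phi(u_j)}_2^2=o(1).
\]
\end{lemma}

\begin{proof}
Let $(\chi_l)_l$ be a locally finite partition of unity on $B_1$, with $\chi_l$ supported in the ball of radius $\eps$ about $a_l\in B_1$. By \eqref{eq_lip}, the map $\sum_l\chi_l(\cdot)\phi(a_l)$ is within $O(\eps)$ of $\phi$. We may thus assume that $\phi$ is continuous. Theorem \ref{th_roydor} (i) then holds for averages of continuous $B_1$-valued functions on a compact group.

Choose $n>k$ with $k^2/(n-1)\le\eps$, and a unital copy of $M_n$ in $B$ with matrix units $e_{ij}$. By Theorem \ref{th_roydor} (ii), there is a *-homomorphism $\sigma:M_n\to N$ with $\sigma-\phi=o(1)$ on $(M_n)_1$. Note that $\tau(\sigma(e_{ii}))\le1/n$. We write $\E$ for the Haar average over $v\in\cl U(M_n)$.

Suppose that $a$ and $b$ are continuous $B_1$-valued functions of $v$, and let $d=\frac12(a-b)$. Then
\[
\E\,(\phi(a)-\phi(b))(\phi(a)-\phi(b))^*\approx4\,\E\,\phi(dd^*)\approx4\,\phi(\E\,dd^*).
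\]
Consequently, for every $i$,
\begin{equation}\label{eq_cont}
\E\,(a-b)(a-b)^*=O(\eps)\ \Longrightarrow\
\E\norm{\sigma(e_{ii})(\phi(a)-\phi(b))}_2^2=\frac{O(\eps)}{n}.
\end{equation}

Let
\[
p=\sum_{i=1}^ke_{ii},\quad Y(v)=\sum_{i=1}^ke_{ii}vu_i,\quad
Z(v)=g\big(Y(v)Y(v)^*\big)Y(v),\quad D=Y-Z,
\]
where $g(s)=\min\{1,s^{-1/2}\}$. Each $Z(v)$ is a contraction, and functional calculus in $pBp$ gives $DD^*\le(YY^*-p)^2$. Moreover,
\[
YY^*-p=\sum_{i\ne j,\ i,j\le k}e_{ii}vu_iu_j^*v^*e_{jj}.
\]
For a fixed $u\in\cl U(B)$, the positive element $\E\,e_{ii}vuv^*e_{ll}vu^*v^*e_{ii}$ is the same for all $l\ne i$, by the invariance of Haar measure under permutation matrices. These $n-1$ elements have sum at most $e_{ii}$. Hence each of the $k$ diagonal corners of the positive element $\E(YY^*-p)^2$ has norm at most $k/(n-1)$, and so
\begin{equation}\label{eq_D}
\norm{\E\,DD^*}\le\frac{k^2}{n-1}\le\eps.
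\end{equation}

Set $\Lambda(v)=\sum_{i=1}^k\sigma(e_{ii}v)\phi(u_i)$ and $\Delta(v)=\phi(Z(v))-\Lambda(v)$. For $i\le k$, approximate multiplicativity gives
\[
\sigma(e_{ii})\Delta(v)=\sigma(e_{ii})\big(\phi(e_{ii}Z(v))-\phi(e_{ii}vu_i)+o(1)\big).
\]
Since $e_{ii}vu_i-e_{ii}Z(v)=e_{ii}D(v)$, it follows from \eqref{eq_cont} and \eqref{eq_D} that
\begin{equation}\label{eq_Delta}
\E\norm{\sigma(e_{ii})\Delta(v)}_2^2=\frac{o(1)}{n},\qquad i\le k.
\end{equation}

Let $w=k^{-1/2}\sum_{i=1}^ke_{1i}$, a partial isometry, and let $L(v)=\sigma(w)\Lambda(v)$. If $s\in M_n$ is a diagonal matrix of signs, then $Z(sv)=sZ(v)$ and $\Lambda(sv)=\sigma(s)\Lambda(v)$. Therefore
\[
\sigma(e_{11})\phi(wZ(sv))-L(sv)=\sigma(ws)\Delta(v)+\sigma(e_{11})\,o(1).
\]
The average of $\norm{\sigma(ws)\Delta(v)}_2^2$ over $s$ is $\frac1k\sum_{i\le k}\norm{\sigma(e_{ii})\Delta(v)}_2^2$. As $sv$ is Haar distributed for each $s$, \eqref{eq_Delta} yields
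\begin{equation}\label{eq_L}
\E\norm{\sigma(e_{11})\phi(wZ(v))-L(v)}_2^2=\frac{o(1)}{n}.
\end{equation}

Now let $P=(P_{ij})\in M_k=pM_np$ be the orthogonal projection onto the space $\{\lambda\in\bb C^k:\sum_i\lambda_iu_i=0\}$, and let $R=1-2P\in\cl U(M_n)$. Since $\sum_iP_{ij}u_i=0$ for every $j$,
\[
wY(Rv)=k^{-1/2}\sum_{j=1}^ke_{1j}v\Big(u_j-2\sum_{i=1}^kP_{ij}u_i\Big)=wY(v).
\]
Thus $wZ(v)-wZ(Rv)=w(D(Rv)-D(v))$, and by \eqref{eq_D} we may apply \eqref{eq_cont} to $wZ(v)$ and $wZ(Rv)$. Using \eqref{eq_L} for both $v$ and $Rv$, we obtain
\[
\E\norm{L(v)-L(Rv)}_2^2=\frac{o(1)}{n}.
\]
On the other hand, if $y_j=\sum_iP_{ij}\phi(u_i)$, then
\[
L(v)-L(Rv)=2k^{-1/2}\sum_{j=1}^k\sigma(e_{1j}v)y_j.
\]
Since $\E\,v^*e_{lj}v=\delta_{lj}/n$, the same average equals $\frac{4}{kn}\sum_j\norm{\sigma(1)y_j}_2^2$. Hence $\frac1k\sum_j\norm{\sigma(1)y_j}_2^2=o(1)$.

If $\sum_j\lambda_ju_j=0$, then $P\lambda=\lambda$ and so $\sum_j\lambda_j(\phi(u_j)-y_j)=0$. The formula $t(u_j)=\sigma(1)(\phi(u_j)-y_j)$ therefore defines a linear map. It has the required property because $\sigma(1)\phi(u_j)-\phi(u_j)=o(1)$.
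\end{proof}

\subsection{The general case}

\begin{theorem}\label{th_lin}
Let $A$ be a unital C*-algebra and $\phi:A_1\to N_1$ an $\eps$-*-homomorphism. There is a linear map $t:A\to L^2(N)$ such that
\[
\sup_{u\in\cl U(A)}\norm{t(u)-\phi(u)}_2=o(1).
\]
\end{theorem}

\begin{proof}
Assume first that $A$ contains a unital copy of every $M_n$, and let $\delta=o(1)$ be the positive bound in Lemma \ref{l_rows}. For a finite set $F\subseteq\cl U(A)$, let $\cl C$ consist of those $c\in\bb R^F$ for which some linear map $t:{\rm span}\,F\to L^2(N)$ satisfies $\norm{t(u)-\phi(u)}_2^2\le c_u$ for all $u\in F$. This set is convex. Suppose that it contains no point all of whose coordinates are less than $2\delta$. By separation, there is a probability vector $\lambda$ with $\sum_u\lambda_uc_u\ge2\delta$ on $\cl C$. Choose a rational probability vector $\lambda'$ with $\lambda\le\frac32\lambda'$. Lemma \ref{l_rows}, applied to a list in which $u$ has frequency $\lambda'_u$, gives $c\in\cl C$ with $\sum_u\lambda_uc_u\le\frac32\delta$, a contradiction.

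Hence there is a linear map $t_F$ on ${\rm span}\,F$ with $\norm{t_F(u)-\phi(u)}_2^2\le2\delta$ for $u\in F$. Let $t(u)$ be the weak limit of $t_F(u)$ along a cofinal ultrafilter on the finite subsets of $\cl U(A)$. Then $t$ respects every linear relation among unitaries, so it extends to the required linear map.

In general, let $M=A^{**}$ and let $\tilde\phi$ be as in Lemma \ref{l_bidual}. Let $z$ be the central projection of the finite type I part of $M$. If $z\ne1$, then $M(1-z)$ contains a unital copy of every $M_n$, and we let $t_1$ be the linear map just constructed for the restriction of $\tilde\phi$ to $M(1-z)$. Otherwise, let $t_1=0$. Choose central projections $z_m\uparrow z$ such that $Mz_m$ is subhomogeneous, and hence nuclear. By Theorem \ref{th_roydor} (ii), there are *-homomorphisms $\sigma_m:Mz_m\to N$ within $o(1)$ of $\tilde\phi$. Let $t_2(a)$ be the weak* limit of $\sigma_m(az_m)$ along a free ultrafilter. Then $t_2$ is linear, and $t_2(a)-\tilde\phi(az)=o(1)$ for $a\in A_1$ by $(\dagger)$. Since $\phi(u)\approx\tilde\phi(u(1-z))+\tilde\phi(uz)$, we may take $t(a)=t_1(a(1-z))+t_2(a)$.
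\end{proof}

\section{Correction in the trace norm}\label{s_L2}

In this section we turn the linear map of Theorem \ref{th_lin} into a correspondence. Throughout, $A$ is a unital C*-algebra, $G=\cl U(A)$ is regarded as a discrete group, and $(N,\tau)$ is a tracial von Neumann algebra.

\subsection{A selection lemma}

By a \emph{finite matrix} we mean a $G\times G$ matrix with finitely many non-zero entries. Finitely many such matrices over $L^p(N)$ lie in a common space $L^p(M_m(N))$. We equip $M_m(N)$ with the trace $\Tr(b)=\sum_i\tau(b_{ii})$, which is not normalised, and with the associated norms $\norm{\cdot}_1$ and $\norm{\cdot}_2$. Let
\[
f(s)=\frac{s}{1+s},\qquad s\ge0.
\]

\begin{lemma}\label{l_concave}
Let $\Gamma=\sum_i\lambda_i\Gamma_i$ be a convex combination of positive finite matrices over $L^1(N)$. Then
\[
\Tr f(\Gamma)-\sum_i\lambda_i\Tr f(\Gamma_i)\ \ge\ \sum_i\lambda_i\norm{f(\Gamma_i)-f(\Gamma)}_2^2.
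\]
\end{lemma}

\begin{proof}
For a finite matrix $z$ over $N$, expanding both sides shows that
\[
\Tr\big((1-z)\Gamma(1-z)^*\big)+\norm{z}_2^2=\Tr f(\Gamma)+\norm{(z-f(\Gamma))(1+\Gamma)^{1/2}}_2^2,
\]
and the same identity holds for each $\Gamma_i$. The left-hand side is affine in $\Gamma$. Take $z=f(\Gamma)$ in all these identities and use $1+\Gamma_i\ge1$.
\end{proof}

Let $\cl P$ be the set of finitely supported probability measures on $G$. We denote convolution by juxtaposition and identify $g\in G$ with its point mass. Fix a linear map $t:A\to L^2(N)$ with $\norm{t(g)}_2\le2$ for all $g\in G$. For $\alpha,\beta\in\cl P$, define
\[
S_{\alpha,\beta}(a)=\Big(\sqrt{\alpha(x)}\ t(xay)\sqrt{\beta(y)}\Big)_{x,y\in G},\qquad a\in A.
\]
This is a finite matrix over $L^2(N)$ which depends linearly on $a$, and $\norm{S_{\alpha,\beta}(u)}_2\le2$ for $u\in G$.

\begin{lemma}\label{l_select}
For every finite set $F\subseteq G$ and every $\eta>0$ there are $\alpha,\beta\in\cl P$ such that $S=S_{\alpha,\beta}$ satisfies, for all $u,v\in F$,
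\begin{align*}
\norm{f(S(u)S(u)^*)-f(S(v)S(v)^*)}_2&\le\eta,\\
\norm{f(S(u)^*S(u))-f(S(v)^*S(v))}_2&\le\eta.
\end{align*}
\end{lemma}

\begin{proof}
Let $\Gamma(\alpha,\beta)=S_{\alpha,\beta}(1)S_{\alpha,\beta}(1)^*$ and $\Gamma'(\alpha,\beta)=S_{\alpha,\beta}(1)^*S_{\alpha,\beta}(1)$. The first is affine in $\beta$ and the second is affine in $\alpha$. Set
\[
H(\alpha,\beta)=\Tr f(\Gamma(\alpha,\beta))=\Tr f(\Gamma'(\alpha,\beta))\in[0,4].
\]
For $g\in G$, the matrix $S_{\alpha,g\beta}(1)$ is obtained from $S_{\alpha,\beta}(g)$ by permuting columns, and $S_{\alpha g,\beta}(1)$ by permuting rows. Hence
\begin{equation}\label{eq_perm}
\Gamma(\alpha,g\beta)=S_{\alpha,\beta}(g)S_{\alpha,\beta}(g)^*,\qquad
\Gamma'(\alpha g,\beta)=S_{\alpha,\beta}(g)^*S_{\alpha,\beta}(g),
\end{equation}
and in particular $H(\alpha g,\beta)=H(\alpha,g\beta)$. Define
\[
h(\mu)=\sup_{\alpha,\beta\in\cl P}\ \sum_{g}\mu(g)H(\alpha g,\beta),\qquad c=\inf_{\mu\in\cl P}h(\mu).
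\]

Let $\kappa>0$ and let $\nu$ be the uniform measure on $F$. Choose $\mu\in\cl P$ with $h(\mu)<c+\kappa$, and let $x,u,y$ be independent random elements of $G$ with laws $\mu,\nu,\mu$. Since $h(\mu\nu\mu)\ge c$, there are $\alpha_0,\beta_0\in\cl P$ such that
\[
\E\,H(\alpha_0xuy,\beta_0)>c-\kappa.
\]
Conditioning on $y$ in the first case and on $x$ in the second, we also have
\[
\E\,H(\alpha_0x,\nu y\beta_0)\le h(\mu),\qquad
\E\,H(\alpha_0x\nu,y\beta_0)=\E\,H(\alpha_0x\nu y,\beta_0)\le h(\mu).
\]
Put $\alpha=\alpha_0x$ and $\beta=y\beta_0$, and consider the following functions of $x$ and $y$:
\[
D_1=H(\alpha,\nu\beta)-\sum_g\nu(g)H(\alpha,g\beta),\quad
D_2=H(\alpha\nu,\beta)-\sum_g\nu(g)H(\alpha g,\beta).
\]
Both are non-negative by Lemma \ref{l_concave}, and the preceding estimates give $\E(D_1+D_2)<4\kappa$. Fix $x$ and $y$ with $D_1+D_2<4\kappa$. By Lemma \ref{l_concave} and \eqref{eq_perm}, for every $g\in F$,
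\begin{align*}
\norm{f(S(g)S(g)^*)-f(\Gamma(\alpha,\nu\beta))}_2^2&\le4|F|\kappa,\\
\norm{f(S(g)^*S(g))-f(\Gamma'(\alpha\nu,\beta))}_2^2&\le4|F|\kappa.
\end{align*}
It remains to take $\kappa=\eta^2/(16|F|)$.
\end{proof}

\subsection{Construction of a Jordan homomorphism}

\begin{proposition}\label{p_jordan}
Let $0<\delta<\frac13$. Let $\psi:G\to\cl U(N)$ be a map with $\psi(1)=1$, and let $t:A\to L^2(N)$ be a linear map with
\[
\norm{t(xuy)-\psi(x)\psi(u)\psi(y)}_2\le\delta,\qquad x,u,y\in G.
\]
Then there exist a right $N$-module $\cl H$, a unital Jordan *-homomorphism $\theta:A\to Q(\cl H)$ and $\xi\in\cl H$ such that, for all $n\in N$ and $u\in G$,
\[
\norm{\xi n}\le\norm{n}_2,\qquad \norm{\xi}\ge1-3\delta,\qquad \norm{\theta(u)\xi-\xi\psi(u)}\le5\sqrt\delta.
\]
\end{proposition}

\begin{proof}
Note that $\norm{t(g)}_2\le2$ on $G$. For each pair $i=(F,\eta)$, choose $\alpha_i,\beta_i$ as in Lemma \ref{l_select} and write $S_i=S_{\alpha_i,\beta_i}$. The pairs are directed by increasing $F$ and decreasing $\eta$. All limits over $i$ are taken along a fixed cofinal ultrafilter.

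Consider the families $(a_i)_i$ of columns over $N$, indexed by $G$ and with finitely many non-zero entries, such that $\sup_i\norm{a_i}<\infty$. Let $\cl K$ be the Hilbert space obtained from them by separation and completion with respect to $\ip{(a_i)}{(a_i')}=\lim_i\tau(a_i'^*a_i)$. Right multiplication by $N$ acts on $\cl K$, and the action is normal because $\norm{(a_in)_i}\le\sup_i\norm{a_i}\,\norm{n}_2$. Uniformly bounded families $(b_i)_i$ of finite matrices over $N$ act by left multiplication. This defines a *-homomorphism into $Q(\cl K)$ that annihilates the families with $\lim_i\norm{b_i}_2=0$.

For $u\in G$, let
\begin{gather*}
z_i(u)=f(S_i(u)S_i(u)^*),\qquad z_i'(u)=f(S_i(u)^*S_i(u)),\\
W_i(u)=(1+S_i(u)S_i(u)^*)^{-1}S_i(u)=(1-z_i(u))S_i(u).
\end{gather*}
Then $\norm{W_i(u)}\le\frac12$, $W_i(u)W_i(u)^*=z_i(u)-z_i(u)^2$ and $W_i(u)^*W_i(u)=z_i'(u)-z_i'(u)^2$. Let $W(u)\in Q(\cl K)$ be the operator defined by $(W_i(u))_i$. By Lemma \ref{l_select},
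\begin{equation}\label{eq_moduli}
W(u)W(u)^*=W(1)W(1)^*,\qquad W(u)^*W(u)=W(1)^*W(1).
\end{equation}

Suppose that $\sum_j\lambda_ju_j=0$ is a linear relation among finitely many unitaries. Since $S_i$ is linear,
\[
\sum_j\lambda_jW_i(u_j)=\sum_j\lambda_j\big(z_i(1)-z_i(u_j)\big)S_i(u_j).
\]
By Lemma \ref{l_select} and H\"older's inequality, the right-hand side tends to zero in $\norm{\cdot}_1$. The left-hand side is uniformly bounded in the operator norm, so it also tends to zero in $\norm{\cdot}_2$. Thus $\sum_j\lambda_jW(u_j)=0$.

Let $b=2(W(1)W(1)^*)^{1/2}$, a positive contraction, and let $\cl H$ be the closure of its range. By \eqref{eq_moduli}, we have $2W(u)=bU(u)$, where $U(u)\in Q(\cl K)$ is a partial isometry with final space $\cl H$ and with initial space independent of $u$. As $b$ is injective on $\cl H$, the operators $U(u)$ also respect all linear relations among unitaries. Hence
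\[
\theta(u)=U(u)U(1)^*|_{\cl H},\qquad u\in G,
\]
extends to a unital linear map $\theta:A\to Q(\cl H)$ that takes unitaries to unitaries. By Theorem \ref{th_jordan} (i), it is a Jordan *-homomorphism.

Consider the isometric columns
\[
c_i=\big(\sqrt{\alpha_i(x)}\,\psi(x)\big)_{x\in G},\qquad r_i=\big(\sqrt{\beta_i(y)}\,\psi(y)^*\big)_{y\in G},
\]
and the unit vectors $c,r\in\cl K$ that they define. For fixed $i$ and $u$, write $S=S_i(u)$ and $V=c_i\psi(u)r_i^*$. Then $V$ is a partial isometry and, by hypothesis, $\norm{S-V}_2\le\delta$. The identity
\[
W_i(u)-\tfrac12V=(1+SS^*)^{-1}\big[(S-V)-S(S-V)^*V\big](1+V^*V)^{-1}
\]
shows that $\norm{W_i(u)-\frac12V}_2\le\frac54\delta$. Therefore $\norm{2W(u)r-c\psi(u)}\le3\delta$.

Let $\xi=U(1)r$ and $\xi'=bc$. These vectors lie in the unit ball of $\cl H$, and $\norm{\xi n}\le\norm{rn}=\norm{n}_2$. Moreover,
\[
{\rm Re}\,\ip{\theta(u)\xi}{\xi'\psi(u)}={\rm Re}\,\ip{2W(u)r}{c\psi(u)}\ge1-3\delta.
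\]
Thus $\norm{\xi}\ge1-3\delta$ and $\norm{\theta(u)\xi-\xi'\psi(u)}\le\sqrt{6\delta}$. The case $u=1$ gives $\norm{\xi-\xi'}\le\sqrt{6\delta}$, and the conclusion follows since $2\sqrt6<5$.
\end{proof}

\begin{theorem}\label{th_L2}
Suppose that $A$ contains two anticommuting unitaries, and let $\phi:A_1\to N_1$ be a normalised $\eps$-*-homomorphism. There exist an $A$-$N$-correspondence $(\pi,\cl H)$ and a contraction $x\in E(\cl H)$ such that
\[
1-\norm{x}_2=o(1),\qquad \sup_{u\in G}\norm{\pi(u)x-x\phi(u)}_2=o(1).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{th_lin}, Proposition \ref{p_jordan} applies with $\psi=\phi|_G$ and $\delta=o(1)$. Let $\theta$ and $\xi$ be as in that proposition, and let $p$ be as in Theorem \ref{th_jordan} (ii). The projection $p$ commutes with $\theta(A)$ and with the right action of $N$. Hence $p\xi$ and $\zeta=(1-p)\xi$ both satisfy the first and the third estimate of the proposition.

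Let $u,v\in G$ satisfy $uv=-vu$, and write $\sim$ for equality of vectors up to $o(1)$. Then
\[
\theta(vu)\zeta=\theta(u)\theta(v)\zeta\sim\zeta\phi(u)\phi(v)\sim\zeta\phi(uv)\sim\theta(uv)\zeta=-\theta(vu)\zeta.
\]
As $\theta(vu)$ is unitary, $\zeta=o(1)$. Let $\cl H$ be the range of $p$, let $\pi=p\theta$, and let $x$ be the contraction determined by $p\xi$.
\end{proof}

\section{Correction in the operator norm}\label{s_norm}

We now prove the main theorem. Theorem \ref{th_L2} will supply a correction on a corner of trace at least one half, and we shall repeat the construction on the complementary corner. To keep the errors under control, we first build an averaging operation that restores a fixed error bound after each step.

\subsection{An almost invariant mean}

A \emph{mean} on a discrete group $G$ is a state $m$ on $\ell^\infty(G)$. We write $m_t(F(t))$ for $m(F)$.

\begin{lemma}\label{l_mean}
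Every group $G$ has a mean $m$ with the following property. Let $F\in\ell^\infty(G)$, and suppose that there are bounded maps $a,b$ from $G$ into a Hilbert space with
\[
|F(st)-\ip{b(t)}{a(s)}|\le\delta,\qquad s,t\in G.
\]
Then $|m_t(F(st))-m(F)|\le2\delta$ for all $s\in G$.
\end{lemma}

\begin{proof}
The group acts on its means by $(s\mu)(F)=\mu_t(F(st))$. Let $\cl M$ be a minimal non-empty, weak* compact, convex, invariant set of means, and take any $m\in\cl M$. It suffices to show that $|\mu_1(F)-\mu_2(F)|\le2\delta$ for all $\mu_1,\mu_2\in\cl M$.

Let $B(\mu)=\mu_t(b(t))$, defined weakly. The map $B$ is affine and weak*-to-weak continuous, and
\begin{equation}\label{eq_B}
|(s\mu)(F)-\ip{B(\mu)}{a(s)}|\le\delta,\qquad s\in G,\ \mu\in\cl M.
\end{equation}
Let $R=\sup_{\mu\in\cl M}\norm{B(\mu)}$ and $\mu_0=\frac12(\mu_1+\mu_2)$. By minimality, the closed convex hull of $G\mu_0$ is $\cl M$. Since $\norm{B(\cdot)}$ is convex and lower semicontinuous, there are $g_n\in G$ with $\norm{B(g_n\mu_0)}\to R$. By the parallelogram law,
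\[
\norm{B(g_n\mu_1)-B(g_n\mu_2)}^2\le4R^2-4\norm{B(g_n\mu_0)}^2\to0.
\]
Apply \eqref{eq_B} to $g_n\mu_1$ and $g_n\mu_2$ with $s=g_n^{-1}$, and let $n\to\infty$.
\end{proof}

\subsection{Partial corrections}

In this subsection, $A$ is unital, $(N,\tau)$ is tracial, and $\phi:A_1\to N_1$ is a normalised $\eps$-*-homomorphism with $\eps\le\frac1{300}$. We fix a mean $m$ on $G=\cl U(A)$ as in Lemma \ref{l_mean}. Given a correspondence $(\pi,\cl H)$ and a contraction $x\in E(\cl H)$, let
\[
x^\sharp=m_g\big(\pi(g)x\phi(g)^*\big),
\]
where the mean is taken in the weak operator topology. Then $x^\sharp$ is a contraction in $E(\cl H)$, and
\begin{equation}\label{eq_sharp}
\norm{x^\sharp-x}\le\sup_{g\in G}\norm{\pi(g)x-x\phi(g)}.
\end{equation}
The same inequality holds with $\norm{\cdot}_2$ on both sides.

\begin{lemma}\label{l_sharp}
For every contraction $x\in E(\cl H)$ and every $s\in G$, we have $\norm{\pi(s)x^\sharp-x^\sharp\phi(s)}\le3\eps$.
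\end{lemma}

\begin{proof}
Fix $n\in N$ with $\norm{n}_2\le1$ and a unit vector $\zeta\in\cl H$. Let
\[
F(g)=\ip{\pi(g)x\phi(g)^*\hat n}{\zeta},\qquad
k(s,t)=\ip{\pi(s)\pi(t)x\phi(t)^*\phi(s)^*\hat n}{\zeta}.
\]
Then $|F(st)-k(s,t)|\le\eps$. Since $\pi(t)x\phi(t)^*$ is a module map,
\[
k(s,t)=\ip{\pi(t)x\phi(t)^*\hat1}{\ \pi(s)^*\zeta\,n^*\phi(s)},
\]
so Lemma \ref{l_mean} applies with $\delta=\eps$. It gives $|m_t(k(s,t))-m(F)|\le3\eps$, that is,
\[
|\ip{(\pi(s)x^\sharp\phi(s)^*-x^\sharp)\hat n}{\zeta}|\le3\eps.
\]
Take the supremum over $n$ and $\zeta$.
\end{proof}

\begin{definition}
A \emph{partial correction} of $\phi$ is a *-homomorphism $\rho:A\to N$ such that $\norm{\rho(u)-\rho(1)\phi(u)}\le30\eps$ for all $u\in G$.
\end{definition}

The next proof follows the method of \cite{Ch77}.

\begin{proposition}\label{p_cut}
For every correspondence $(\pi,\cl H)$ and every contraction $x\in E(\cl H)$, there is a partial correction $\rho$ with $\norm{x^\sharp(1-\rho(1))}\le\frac34$.
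\end{proposition}

\begin{proof}
Write $y=x^\sharp$ and $\delta=3\eps\le\frac1{100}$. By Lemma \ref{l_sharp},
\[
\norm{\pi(u)yy^*\pi(u)^*-yy^*}\le2\delta,\qquad u\in G.
\]
As $\Tr(yy^*)\le1$, the weak* closed convex hull of $\{\pi(u)yy^*\pi(u)^*:u\in G\}$ is a closed, bounded, convex subset of $L^2(Q(\cl H),\Tr)$. Its unique element $d$ of least $L^2$-norm commutes with $\pi(A)$. It satisfies $0\le d\le1$ and $\norm{d-yy^*}\le2\delta$.

Let $q$ be the spectral projection of $d$ for $[\frac12,1]$. Then $q$ commutes with $\pi(A)$ and $qyy^*q\ge\frac14q$. Let $h=(qyy^*q)^{-1/2}$, computed in $qQ(\cl H)q$, and let $w=hqy\in E(\cl H)$. Since $ww^*=q$, the formula $\rho(a)=w^*\pi(a)w$ defines a *-homomorphism from $A$ into $N$.

For operators $a,b\ge\frac14$ we have $\norm{a^{-1/2}-b^{-1/2}}\le4\norm{a-b}$, by the resolvent identity and the formula $a^{-1/2}=\frac1\pi\int_0^\infty(a+s)^{-1}s^{-1/2}\,ds$. Hence $\norm{\pi(u)h-h\pi(u)}\le8\delta$. Since $\norm{h}\le2$,
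\[
\norm{\rho(u)-\rho(1)\phi(u)}\le\norm{\pi(u)w-w\phi(u)}\le8\delta+2\delta=30\eps.
\]
Finally, $qy(1-w^*w)=0$, and so
\[
\norm{y(1-\rho(1))}^2\le\norm{(1-q)yy^*(1-q)}\le\tfrac12+2\delta<\tfrac9{16}.\qedhere
\]
\end{proof}

\begin{corollary}\label{c_cut}
Let $(\pi,\cl H)$ be a correspondence and $x\in E(\cl H)$ a contraction.
\begin{enumerate}[\rm(i)]
\item If $x$ is a partial isometry and $\sup_u\norm{\pi(u)x-x\phi(u)}\le\frac15$, there is a partial correction $\rho$ with $\tau(\rho(1))\ge\tau(x^*x)$.
\item If $\norm{x}_2-\sup_u\norm{\pi(u)x-x\phi(u)}_2\ge\frac9{10}$, there is a partial correction $\rho$ with $\tau(\rho(1))\ge\frac12$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\rho$ be as in Proposition \ref{p_cut}, and let $e=\rho(1)$.

(i) By \eqref{eq_sharp}, $\norm{x(1-e)}<1$. Thus $x^*x\wedge(1-e)=0$, and $x^*x$ is equivalent to a subprojection of $e$.

(ii) By the trace norm version of \eqref{eq_sharp},
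\[
\tfrac{81}{100}\le\norm{x^\sharp e}_2^2+\norm{x^\sharp(1-e)}_2^2\le\tau(e)+\tfrac9{16}(1-\tau(e)),
\]
which forces $\tau(e)\ge\frac12$.
\end{proof}

\begin{proposition}\label{p_ucp}
Suppose that $A$ contains two anticommuting unitaries. If $\eps$ is below an absolute threshold, there is a unital completely positive map $\Phi:A\to N$ with $\norm{\Phi(u)-\phi(u)}\le30\eps$ for all $u\in G$.
\end{proposition}

\begin{proof}
Let $\rho$ be a partial correction with $e=\rho(1)\ne1$, and write $e^\perp=1-e$. We claim that there is a partial correction $\rho'$ with
\begin{equation}\label{eq_half}
1-\tau(\rho'(1))\le\tfrac12(1-\tau(e)).
\end{equation}
The implied constants below are absolute. In particular, they do not depend on $\rho$.

We have $\norm{e\phi(u)e^\perp}\le30\eps$ for $u\in G$. Since $\phi(u^*)\approx\phi(u)^*$, also $e^\perp\phi(u)e=O(\eps)$. By \eqref{eq_four}, $e\phi(a)\approx\phi(a)e$ for all $a\in A_1$. Remark \ref{r_normalise} now gives a normalised $O(\eps)$-*-homomorphism $\phi_1$ into $e^\perp Ne^\perp$ with $\phi_1\approx e^\perp\phi(\cdot)e^\perp$. Apply Theorem \ref{th_L2} and Corollary \ref{c_cut} (ii) to $\phi_1$, using the normalised trace of $e^\perp Ne^\perp$. We obtain a *-homomorphism $\rho_1:A\to e^\perp Ne^\perp$ such that
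\[
\tau(\rho_1(1))\ge\tfrac12\tau(e^\perp),\qquad \rho_1(u)\approx\rho_1(1)\phi_1(u)\approx\rho_1(1)\phi(u),\quad u\in G.
\]
Then $\pi=\rho+\rho_1$ is a *-homomorphism and $\pi(u)\approx p\phi(u)$, where $p=\pi(1)$. Apply Corollary \ref{c_cut} (i) to the original map $\phi$, the correspondence $(\pi,pL^2(N))$ and the partial isometry $x=p$. This yields a partial correction $\rho'$ of $\phi$ with $\tau(\rho'(1))\ge\tau(p)$, which proves \eqref{eq_half}.

Starting from $\rho=0$, we find partial corrections $\rho^{(n)}$ with $\tau(\rho^{(n)}(1))\to1$, so that $\rho^{(n)}(1)\to1$ strongly. Any point-weak* cluster point $\Phi$ of this sequence has the stated properties.
\end{proof}

\subsection{The stability theorem}

\begin{theorem}\label{th_main}
There is an absolute constant $C$ with the following property. Let $A$ be a C*-algebra, $N$ a finite von Neumann algebra and $\eps>0$. For every $\eps$-*-homomorphism $\phi:A_1\to N_1$ there is a *-homomorphism $\rho:A\to N$ such that
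\[
\sup_{a\in A_1}\norm{\phi(a)-\rho(a)}\le C\eps.
\]
\end{theorem}

\begin{proof}
For $\eps$ above any fixed threshold we may take $\rho=0$, so we assume that $\eps$ is small. By Lemma \ref{l_bidual}, we may assume that $A$ is unital. The element $\phi(1)$ is within $O(\eps)$ of a projection $e\in N$, and $\phi\approx e\phi(\cdot)e$. If $e=0$, take $\rho=0$. Otherwise, replace $N$ by $eNe$. By Remark \ref{r_normalise}, we may then assume that $\phi$ is normalised. As the estimate is uniform, we may work in each summand of a central decomposition of $N$, and so assume that $N$ is tracial.

Applying $\phi$ entrywise gives a map $\phi^{(2)}:M_2(A)_1\to M_2(N)$ to which Remark \ref{r_normalise} applies. It is therefore within $O(\eps)$ of a normalised $O(\eps)$-*-homomorphism. The algebra $M_2(A)$ contains two anticommuting unitaries. By Proposition \ref{p_ucp}, there is a unital completely positive map $\Psi:M_2(A)\to M_2(N)$ with $\Psi(U)\approx\phi^{(2)}(U)$ for all unitaries $U$. Let $\Phi(a)$ be the $(1,1)$-entry of $\Psi(a\oplus a)$. Then $\Phi:A\to N$ is unital and completely positive, and $\Phi(u)\approx\phi(u)$ for $u\in\cl U(A)$.

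Write $\Phi=x^*\pi(\cdot)x$ with $x$ an isometry, as in Subsection \ref{ss_corr}. For $u\in\cl U(A)$,
\[
\norm{\pi(u)x-x\phi(u)}^2=\norm{2-\phi(u)^*\Phi(u)-\Phi(u)^*\phi(u)}=O(\eps).
\]
Corollary \ref{c_cut} (i) gives a partial correction $\rho$ with $\tau(\rho(1))=1$, that is, with $\rho(1)=1$. Hence $\rho(u)\approx\phi(u)$ for all unitaries $u$, and \eqref{eq_four} completes the proof.
\end{proof}

\begin{remark}
The linear rate is optimal, as the map $\lambda\mapsto(1-\eps)\lambda$ on $\bb C$ shows. By \cite[Section 3]{Roydor}, ``finite'' cannot be replaced by ``semifinite'' for any non-nuclear $A$, whatever rate is allowed.
\end{remark}

\section{Near inclusions and almost multiplicative maps}\label{s_app}

We finish with the consequences of Theorem \ref{th_main} for the problems of Christensen and Johnson.

\subsection{Near inclusions}

For von Neumann algebras $M,N\subseteq\cl B(\cl H)$ containing the identity operator, we write $M\subseteq_\gamma N$ if for every $a\in M_1$ there is $n\in N$ with $\norm{a-n}\le\gamma$. For part (ii) of Theorem \ref{th_near} we need the universal hyperreflexivity constant of \cite{O_sim}.

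\begin{theorem}[\cite{O_sim}]\label{th_hyper}
There is an absolute constant $K$ such that, for every von Neumann algebra $R\subseteq\cl B(\cl H)$ and every $X\in\cl B(\cl H)$,
\[
{\rm dist}(X,R)\le K\sup\{\norm{(1-p)Xp}:p\in R'\text{ is a projection}\}.
\]
\end{theorem}

\begin{theorem}\label{th_near}
There are absolute constants $\gamma_0>0$ and $C$ with the following property. Let $M\subseteq_\gamma N$ be a near inclusion of von Neumann algebras on $\cl H$, with $N$ finite and $0<\gamma\le\gamma_0$.
\begin{enumerate}[\rm(i)]
\item There is an injective unital *-homomorphism $\rho:M\to N$ such that $\norm{\rho(a)-a}\le C\gamma\norm{a}$ for all $a\in M$.
\item There is a unitary $w\in\cl B(\cl H)$ with $\norm{w-1}\le C\gamma$ and $wMw^*\subseteq N$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) For $a\in M_1$, choose $\phi(a)\in N_1$ with $\norm{\phi(a)-a}\le2\gamma$. Then $\phi$ is a $6\gamma$-*-homomorphism, and Theorem \ref{th_main} gives a *-homomorphism $\rho$ within $O(\gamma)$ of the inclusion of $M$ into $\cl B(\cl H)$. Once this distance is less than one, $\rho$ is injective and unital.

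(ii) Let $D=\{a\oplus\rho(a):a\in M\}\subseteq\cl B(\cl H\oplus\cl H)$, and let $X$ be the operator matrix with $1$ in position $(2,1)$ and zeros elsewhere. Then $dX-Xd=O(\gamma)$ for $d\in D_1$ and, by Kaplansky's density theorem, for $d\in(D'')_1$. Theorem \ref{th_hyper} gives $X'\in D'$ with $X'-X=O(\gamma)$. The $(2,1)$-entry $y$ of $X'$ satisfies $y-1=O(\gamma)$ and $ya=\rho(a)y$ for all $a\in M$. Thus $y$ is invertible and $|y|$ commutes with $M$. The unitary $w=y|y|^{-1}$ satisfies $w-1=O(\gamma)$ and $waw^*=\rho(a)$.
\end{proof}

\begin{remark}
In contrast with \cite{Ch77}, the algebras $M$ and $N$ need not lie in a common finite von Neumann algebra. By Theorem \ref{th_near}, $M$ has every isomorphism-invariant property shared by all von Neumann subalgebras of $N$. For example, by \cite{CJ}, no II$_1$ factor with property (T) is $\gamma_0$-contained in a free group factor, in any representation.
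\end{remark}

\subsection{Almost multiplicative linear maps}

A pair $(A,B)$ of Banach algebras is called \emph{AMNM} \cite{Johnson} if, for all $K,\eta>0$, there is $\eps>0$ such that every linear map $T:A\to B$ with
\begin{equation}\label{eq_amnm}
\norm{T}\le K,\qquad \norm{T(ab)-T(a)T(b)}\le\eps\norm{a}\norm{b},\quad a,b\in A,
\end{equation}
is within $\eta$ of a homomorphism. No compatibility with an involution is assumed. The next proof is an approximate version of the unitarisation of bounded groups in finite von Neumann algebras \cite{VZ}.

\begin{theorem}\label{th_amnm}
For every $K\ge1$ there is a constant $C_K$ with the following property. Let $A$ be a C*-algebra, $N$ a finite von Neumann algebra and $\eps>0$, and let $T:A\to N$ be a linear map satisfying \eqref{eq_amnm}. Then there are a *-homomorphism $\rho:A\to N$ and an invertible element $b\in N$ such that $\norm{T-b\rho(\cdot)b^{-1}}\le C_K\eps$. In particular, the pair $(A,N)$ is AMNM.
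\end{theorem}

\begin{proof}
In this proof the implied constants may depend on $K$, and we may assume that $\eps$ is small in terms of $K$. Adjoin a new unit to $A$ and send it to $1$. This replaces $K$ by $2K+1$ and $\eps$ by $4\eps$, so we may assume that $A$ and $T$ are unital. Our bounds on $b$ and $b^{-1}$ will depend only on $K$, so we may also assume that $N$ is tracial.

Let $m$ be a mean on $G=\cl U(A)$ as in Lemma \ref{l_mean}, and let $h=m_g(T(g)T(g)^*)\in N$. Since $\norm{T(g)T(g^*)-1}\le\frac12$, we have $(2K)^{-2}\le h\le K^2$. Fix $n_1,n_2\in N$ with $\norm{n_1}_2,\norm{n_2}_2\le1$, and let $F(g)=\tau(n_2^*T(g)T(g)^*n_1)$. Then
\begin{align*}
F(st)&\approx\tau\big(n_2^*T(s)T(t)T(t)^*T(s)^*n_1\big)\\
&=\ip{T(t)T(t)^*}{T(s)^*n_2n_1^*T(s)}_{L^2(N)}.
\end{align*}
By Lemma \ref{l_mean}, $\tau(n_2^*(T(s)hT(s)^*-h)n_1)=O(\eps)$. Hence $T(s)hT(s)^*\approx h$ for all $s\in G$.

Let $b=h^{1/2}$ and $T'=b^{-1}T(\cdot)b$. Then $T'(u)T'(u)^*\approx1$ for $u\in G$, and so
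\[
T'(u^*)\approx T'(u^*)T'(u)T'(u)^*\approx T'(u)^*.
\]
By linearity, $T'(a^*)\approx T'(a)^*$ on $A_1$. Remark \ref{r_normalise} (i) and Theorem \ref{th_main} now give a *-homomorphism $\rho\approx T'$, and therefore $T\approx b\rho(\cdot)b^{-1}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFT} V. Alekseev, I. Farah and A. Thom, \emph{Ulam stability for classes of nuclear C*-algebras}, arXiv:2606.03757 (2026).

\bibitem{AT} V. Alekseev and A. Thom, \emph{The hyperfinite II$_1$-factor is Ulam stable}, arXiv:2606.07369 (2026).

\bibitem{AP} C. Anantharaman and S. Popa, \emph{An introduction to II$_1$ factors}, book manuscript.

\bibitem{BM} M. Burger and N. Monod, \emph{Continuous bounded cohomology and applications to rigidity theory}, Geom. Funct. Anal. 12 (2002), 219--280.

\bibitem{Ch77} E. Christensen, \emph{Perturbations of operator algebras II}, Indiana Univ. Math. J. 26 (1977), 891--904.

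\bibitem{Ch80} E. Christensen, \emph{Near inclusions of C*-algebras}, Acta Math. 144 (1980), 249--265.

\bibitem{CJ} A. Connes and V. Jones, \emph{Property T for von Neumann algebras}, Bull. London Math. Soc. 17 (1985), 57--62.

\bibitem{DP} S. Das and J. Peterson, \emph{Poisson boundaries of II$_1$ factors}, Compos. Math. 158 (2022), 1746--1776.

\bibitem{Farah} I. Farah, \emph{All automorphisms of the Calkin algebra are inner}, Ann. of Math. (2) 173 (2011), 619--661.

\bibitem{Johnson} B. E. Johnson, \emph{Approximately multiplicative maps between Banach algebras}, J. London Math. Soc. (2) 37 (1988), 294--316.

\bibitem{KK} R. V. Kadison and D. Kastler, \emph{Perturbations of von Neumann algebras I. Stability of type}, Amer. J. Math. 94 (1972), 38--54.

\bibitem{Kai} V. A. Kaimanovich, \emph{Double ergodicity of the Poisson boundary and applications to bounded cohomology}, Geom. Funct. Anal. 13 (2003), 852--861.

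\bibitem{MV} P. McKenney and A. Vignati, \emph{Ulam stability for some classes of C*-algebras}, Proc. Roy. Soc. Edinburgh Sect. A 149 (2019), 45--59.

\bibitem{NA} I. Namioka and E. Asplund, \emph{A geometric proof of Ryll-Nardzewski's fixed point theorem}, Bull. Amer. Math. Soc. 73 (1967), 443--445.

\bibitem{O_sim} OpenAI, \emph{Kadison's similarity theorem through uniform derivation estimates}, preprint (2026), github.com/openai/math.

\bibitem{O_near} OpenAI, \emph{Near inclusions of von Neumann algebras without small spatial embeddings}, preprint (2026), github.com/openai/math.

\bibitem{O_KK} OpenAI, \emph{Universal strong Kadison--Kastler stability}, preprint (2026), github.com/openai/math.

\bibitem{O_KR} OpenAI, \emph{Vanishing of higher bounded Hochschild cohomology}, preprint (2026), github.com/openai/math.

\bibitem{Pisier} G. Pisier, \emph{Remarks on the similarity degree of an operator algebra}, Internat. J. Math. 12 (2001), 403--414.

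\bibitem{Roydor} J. Roydor, \emph{Ulam stability characterizes nuclearity for C*-algebras}, arXiv:2612.17058 (2026).

\bibitem{RD} B. Russo and H. A. Dye, \emph{A note on unitary operators in C*-algebras}, Duke Math. J. 33 (1966), 413--416.

\bibitem{Stormer} E. St{\o}rmer, \emph{On the Jordan structure of C*-algebras}, Trans. Amer. Math. Soc. 120 (1965), 438--447.

\bibitem{Ulam} S. M. Ulam, \emph{A collection of mathematical problems}, Interscience, New York, 1960.

\bibitem{VZ} F.-H. Vasilescu and L. Zsid\'o, \emph{Uniformly bounded groups in finite W*-algebras}, Acta Sci. Math. (Szeged) 36 (1974), 189--192.

\end{thebibliography}

\end{document}
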